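\documentclass[10pt]{amsart}
\usepackage[a4paper,text={140mm,220mm},centering]{geometry}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\cT{\mathcal{T}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\fs{\mathfrak{s}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\csum{\mathbin{\#}}
\def\rhot{\rho^{(2)}}
\def\Bl{B\ell}
\def\HMbar{\overline{\mathit{HM}}}
\def\HMto{\check{\mathit{HM}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ind}{ind}
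\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Amenable covers and the fractal nature of topologically slice knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every composition of $n$ doubling operators carries the $k$th term of the bipolar filtration of topologically slice knots to a set of infinite rank in the $(k+n)$th graded quotient, for all $k\ge1$. We also show that a satellite operator which is nonconstant modulo some term of the rational solvable filtration has infinite rank on topologically slice companions. The proofs use a smooth slicing obstruction that works at every depth of the derived series. It is obtained by applying Seiberg--Witten theory to F{\o}lner domains in amenable covers of 4-manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cT$ be the group of smooth concordance classes of topologically slice knots. Cochran, Harvey and Horn~\cite{CHH} organized this group by the \emph{bipolar filtration}
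\[
\cT\supset\cT_0\supset\cT_1\supset\cdots\supset\cT_n\supset\cdots,
\]
whose $n$th term is defined using definite 4-manifolds and the $n$th derived subgroups of their fundamental groups. Cha and Kim~\cite{CK} proved that $\cT_n/\cT_{n+1}$ has infinite rank for $n\ge2$; see \cite{CH,KKK,Cha21} for the lower terms and for refinements. In these works the depth is detected by topological $L^2$-signatures, and gauge theory is applied only to cyclic branched covers. Cha and Kim asked whether smooth invariants can be tied more closely to the fundamental group, and whether they can then detect large images of complicated satellite operators deep in~$\cT$. This paper answers both questions positively.

Let $R$ be a knot, and let $\eta=\eta_1\cup\dots\cup\eta_r$ be a trivial link in $S^3$ disjoint from $R$. The \emph{satellite operator} $P(J)=R(\eta;J)$ ties a copy of $J$ into the strands of $R$ passing through each \emph{axis} $\eta_a$. We call $P$ a \emph{doubling operator} if $R$ is slice, $\lk(R,\eta_a)=0$ for all $a$, and the rational Blanchfield pairing satisfies $\Bl(\eta_a,\eta_b)\ne0$ for some $a,b$, possibly equal. The standard examples are the stevedore pattern and the knot $9_{46}$ with both bands infected.

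Cochran, Harvey and Leidy \cite{CHL09,CHL11} proposed that the concordance group is fractal, with operators of this kind as self-similarities. Their evidence comes from $L^2$-signatures and says nothing about topologically slice companions. A doubling operator maps $\cT_k$ into $\cT_{k+1}$, so one can ask whether the same picture holds inside $\cT$. Our main result shows that it does, in the sense of rank, for all compositions of doubling operators at once.

\begin{theoremalpha}\label{thm:A}
For each $k\ge1$ there are knots $L_1,L_2,\ldots$ in $\cT_k$ with the following property. If $P$ is any composition of $n\ge0$ doubling operators, then for some $i_0$ the knots $P(L_i)$, $i\ge i_0$, are linearly independent in $\cT_{k+n}/\cT_{k+n+1}$.
\end{theoremalpha}

The case $n=0$ recovers the theorem of Cha and Kim. For $n\ge1$, correction terms of cyclic covers cannot prove Theorem~\ref{thm:A}. Indeed, if $L\in\cT_0$ and $U$ is the unknot, then the prime power branched covers of $P(L)$ and of the slice knot $P(U)$ are joined by diagonal definite cobordisms of both signs, so all their correction terms agree.

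The second result applies to arbitrary satellite operators. It says that an operator which is visible to the theory of Cochran, Orr and Teichner~\cite{COT03} remains large on $\cT$, where that theory gives no information. Rational solvability is recalled in Section~\ref{sec:general}.

\begin{theoremalpha}\label{thm:B}
Let $P$ be a satellite operator. Suppose $P(J)\csum-P(U)$ is not rationally $n$-solvable for some knot $J$ and some $n\ge1$. Then the knots $P(L)\csum-P(U)$, $L\in\cT$, generate a subgroup of infinite rank in $\cT/\bigcap_m\cT_m$.
\end{theoremalpha}

Hedden and Pinz\'on-Caicedo~\cite{HP} conjectured that nonconstant satellite operators have infinite rank. Theorem~\ref{thm:B} proves this, using only topologically slice companions, for the operators in question. The criteria in \cite{HP,DHMS} involve the lifts of the axis to a cyclic branched cover. The results on iterated operators in \cite{CHL09,CHL11,CTK} need companions with nonzero signatures.

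\subsubsection*{A smooth obstruction from amenable covers}

Let $D$ be the positive untwisted Whitehead double of the right-handed trefoil $T$, and let $D_N$ be the connected sum of $N$ copies of $D$. It has Alexander polynomial one, so it is topologically slice~\cite{FQ}.

For a framed link $\eta$ in a 3-manifold $M$, let $M(\eta;J)$ be the result of \emph{infection}: a neighborhood of each component is replaced by the knot exterior $E_J$, with the meridian of $J$ matched to the framing curve and the longitude of $J$ matched to the meridian of the component. Given $\phi\colon\pi_1(X)\to\Gamma$, we say that a 4-manifold $X$ is \emph{negative over $\Gamma$} if $x\cdot x\le0$ for every second homology class $x$ of the associated $\Gamma$-cover.

\begin{theoremalpha}\label{thm:C}
For each closed connected 3-manifold $M$ there is a number $N(M)$ with the following property. Let $\eta$ be a framed link in $M$, let $N>N(M)$, and let $X$ be a compact connected smooth 4-manifold with $\partial X=M(\eta;D_N)$. Let $\phi\colon\pi_1(X)\to\Gamma$ be a homomorphism to an amenable group, with abelian image on each copy of $\pi_1(E_{D_N})$. If $X$ is negative over $\Gamma$, then $\phi$ kills the meridian of every copy of~$D_N$.
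\end{theoremalpha}

Thus, in the smooth category, $D_N$ behaves as a knot with large signature does in the topological category. The number $N(M)$ plays the role of the Cheeger--Gromov bound~\cite{CG}. It does not depend on $X$ or $\Gamma$, over which one has no control in applications.

We do not prove that any doubling operator is injective. The method also needs $N$ to be large, and it does not cover $k=0$ in Theorem~\ref{thm:A}.

\subsubsection*{Relation to earlier methods}

Gauge theory was applied to infinite cyclic covers by Taubes~\cite{Ta}, and Donaldson's theorem was applied to finite cyclic covers in~\cite{FHMT}. We use the argument of Fr{\o}yshov~\cite{Fr}, which bounds the forms of definite fillings of a 3-manifold. As in Behrens and Golla~\cite{BG}, twisted coefficients handle positive first Betti number. Geometric bounds for Fr{\o}yshov invariants of hyperbolic manifolds, under spectral hypotheses, appear in \cite{LL,Lin}. We need a bound that is linear in the volume, without such hypotheses. The use of Blanchfield duality follows \cite{COT03,CHL09,Cha14}. The form of our examples and the treatment of linear combinations are adapted from \cite{CHH,CK}.

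\subsubsection*{Outline of the proof and of the paper}

The knots $L_i$ are obtained from $9_{46}$ by tying a knot with large signature into one band and $D_N$ into the other. In Section~\ref{sec:examples} we turn a linear relation into a 4-manifold which is negative over a solvable group $\Gamma$, and show that the meridian of one of the two bands survives in $\Gamma$. Section~\ref{sec:case1} excludes the first band using $\rho$-invariants. Section~\ref{sec:case2} excludes the second by proving Theorem~\ref{thm:C}. There we cut a large F{\o}lner domain out of the $\Gamma$-cover and trade the lifts of the trefoils for $E_8$ summands of its intersection form. The number of summands per unit of boundary volume is proportional to $N$, which contradicts a bound proved in Section~\ref{sec:volume}. Theorem~\ref{thm:B} is proved in Section~\ref{sec:general}.

\section{The knots and the reduction to two cases}\label{sec:examples}

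\subsection{Negatons}

Manifolds are smooth and oriented. Write $M(K)$ for zero surgery on a knot $K$, and $G^{(n)}$ for the derived series of a group~$G$.

\begin{definition}[{\cite[Definition 5.1]{CHH}}]
An \emph{$n$-negaton} for $K$ is a compact connected 4-manifold $X$ with $\partial X=M(K)$ such that:
\begin{enumerate}
\item $H_1(M(K))\to H_1(X)$ is an isomorphism, and the meridian normally generates $\pi_1(X)$;
\item $H_2(X)$ has a basis of disjoint closed connected surfaces $\Sigma_j$ with $\Sigma_j\cdot\Sigma_j=-1$, whose fundamental groups map into $\pi_1(X)^{(n)}$.
\end{enumerate}
If one exists, $K$ is \emph{$n$-negative}. The knot $K$ is \emph{$n$-positive} if $-K$ is $n$-negative. The subgroup $\cT_n\subset\cT$ consists of the classes which are both.
\end{definition}

We use three standard constructions; see \cite[Section 3]{CHH}.
\begin{enumerate}[label=(N\arabic*)]
\item\label{N1} A knot which can be unknotted by changing negative (resp.\ positive) crossings is $0$-negative (resp.\ $0$-positive).
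\item\label{N2} Suppose $K$ is obtained from a slice knot $Q$ by infection with $J$ along curves in $\pi_1(E_Q)^{(n)}$, and $V$ is a $k$-negaton for $J$. Glue one copy of $V$ for each curve to a slice disk exterior for $Q$, along solid tori. The result is an $(n+k)$-negaton for $K$. Its second homology is the sum of those of the copies of $V$, and their fundamental groups map into its $n$th derived subgroup.
\item\label{N3} Gluing $n$-negatons for two knots along meridional solid tori gives an $n$-negaton for their connected sum, with the same surfaces. Attaching the homology cobordism of zero surgeries given by a concordance produces an $n$-negaton for any concordant knot.
\end{enumerate}
By \ref{N2} and its mirror image, a doubling operator maps $\cT_k$ into $\cT_{k+1}$. Also, $T$ is $0$-positive, and $D$ is obtained from the unknot by infection with $T$ along a null-homotopic curve. Hence $D_N$ is $m$-positive for every~$m$.

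Let $S$ denote the $(-2)$-twisted Whitehead doubling operator with negative clasp. Then $S(U)$ is a stevedore knot, which is slice, and the axis generates its rational Alexander module. So $S$ is a doubling operator. By \ref{N1}, $S(J)$ is $0$-negative for every~$J$.

\subsection{Construction of the knots}

Let $\sigma_J$ be the Levine--Tristram signature function, and put
\[
\rho(J,\Z_p)=\frac1p\sum_{a=0}^{p-1}\sigma_J(e^{2\pi a\sqrt{-1}/p}).
\]
In \cite[Section 4]{CK}, Cha and Kim construct odd primes $p_i$ and $0$-negative knots $J_i$ such that $\rho(J_i,\Z_{p_i})\ne0$, and $\rho(J_j,\Z_{p_i})=0$ for $j>i$. After taking connected sums of copies we have
\begin{equation}\label{eq:J}
|\rho(J_i,\Z_{p_i})|>i,\qquad \rho(J_j,\Z_{p_i})=0\quad(j>i).
\end{equation}

From now on $R$ is the knot $9_{46}$, and $\alpha,\beta$ are the linking circles of the two bands of its standard genus one Seifert surface. Write $R(J,J')$ for the result of infection with $J$ along $\alpha$ and with $J'$ along $\beta$. Cutting a band shows that $R(J,U)$ and $R(U,J')$ are slice. From the Seifert matrix $\left[\begin{smallmatrix}0&2\\1&0\end{smallmatrix}\right]$ we get $\Bl(\alpha,\beta)=(t-1)/(1-2t)$. This is nonzero in $\F_p(t)/\F_p[t^{\pm1}]$ for every odd prime~$p$.

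There are countably many compositions of doubling operators. List them, including the identity, as $P_1,P_2,\ldots$. Using the constants of Theorem~\ref{thm:C}, choose positive integers $N_i$ with
\begin{equation}\label{eq:N}
N_i>N\big(M(P_a(R(J_i,U)))\big)\qquad\text{for all }a\le i,
\end{equation}
and define
\[
L_i=R(J_i,D_{N_i}).
\]
Since $R(J_i,U)$ is slice, $L_i$ is topologically slice and $m$-positive for all $m$. Since $R(U,D_{N_i})$ is slice, $L_i$ is $1$-negative. Thus $L_i\in\cT_1$.

We will prove Theorem~\ref{thm:A} for $k=1$ with these knots. For general $k$ the knots $S^{k-1}(L_i)$ then work, by the case $k=1$ applied to $P\circ S^{k-1}$.

\subsection{Two lemmas on solvable covers}

Let $X$ be a negaton for $K$ and let $\pi=\pi_1(X)$. The rational derived series is given by $\pi_r^{(0)}=\pi$ and $\pi_r^{(m+1)}=\Ker\{\pi_r^{(m)}\to H_1(\pi_r^{(m)};\Q)\}$. Put
\[
\Gamma_m=\pi/\pi_r^{(m)},\qquad
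\Gamma_{m,p}=\pi/\Ker\{\pi_r^{(m)}\to H_1(\pi_r^{(m)};\F_p)\}.
\]
These groups are solvable of length at most $m$ and $m+1$, so they are amenable. Let $\F$ be $\Q$ or $\F_p$. The ring $\F\Gamma_m$ is an Ore domain; call its skew field of fractions $\cK$. The group $\Gamma_m$ lies in Strebel's class $D(\F)$, and $\Gamma_{m,p}$ lies in $D(\F_p)$; see \cite{St} and \cite[Lemma 6.8]{CO}. Consequently
\begin{equation}\label{eq:rank}
\dim_\cK H_2(X;\cK)\le b_2(X),\qquad b_2^{(2)}(X;\Gamma)\le b_2(X)\quad\text{for }\Gamma=\Gamma_m,\ \Gamma_{m,p}.
\end{equation}
The first inequality holds because, by the defining property of $D(\F)$, augmentation cannot increase the rank of a matrix over $\F\Gamma_m$. The second is \cite[Theorem 3.11]{Cha14}. In both we use $\dim H_2(X;\F)=b_2(X)$.

Say that a loop has \emph{level $j$} if it lies in $\pi_r^{(j)}\smallsetminus\pi_r^{(j+1)}$. The meridian of $K$ has level~$0$. The next lemma is a version of an argument in \cite{CHL09,Cha14}.

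\begin{lemma}\label{lem:survive}
Let $X$ be an $m$-negaton, and let $E_J\subset\partial X$ be a knot exterior whose meridian $\mu$ has level~$j$.
\begin{enumerate}
\item Suppose $j+1\le m$. Let $x,y\subset E_J$ be null-homologous curves whose Blanchfield pairing over $\F$ is nonzero. Then $x,y\in\pi_r^{(j+1)}$, and one of them is nonzero in $H_1(\pi_r^{(j+1)};\F)$.
\item Suppose $J=P(L)$, where $P$ is a composition of $n$ doubling operators and $j+n\le m$. Then some copy of $E_L$ in $E_J$ has meridian of level $j+n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\Gamma=\Gamma_{j+1}$. Since $\mu$ normally generates $\pi_1(E_J)$, this group maps into the torsion-free abelian group $\pi_r^{(j)}/\pi_r^{(j+1)}$. So $\pi_1(E_J)\to\Gamma$ is the abelianization onto $\langle\mu\rangle\cong\Z$. In particular $x,y\in\pi_r^{(j+1)}$. The surfaces $\Sigma_a$ lift to the $\Gamma$-cover. Their lifts have equivariant intersection matrix $-I$, so by \eqref{eq:rank} they form a basis of $H_2(X;\cK)$.

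We may take $x,y$ disjoint. Suppose their lifts to one component of the preimage of $E_J$ bound 2-chains $A,B$ with $\F$ coefficients in the cover of $X$. Inside that component, $\Delta x=\partial A_0$ for some 2-chain $A_0$ and some nonzero $\Delta\in\F[\mu^{\pm1}]$. The cycle $A-\Delta^{-1}A_0$ has the same intersections with the lifted surfaces as $A$ has. Its class is therefore an $\F\Gamma$-linear combination of these surfaces, and its intersection with the relative cycle $B$ lies in $\F\Gamma$.

Modulo $\F\Gamma$, this intersection equals $\pm\Delta^{-1}\lambda(A_0,y)$, where $\lambda$ is the equivariant intersection number in the infinite cyclic cover of $E_J$. This element represents $\pm\Bl(x,y)$. Since $\F(\mu)\cap\F\Gamma=\F[\mu^{\pm1}]$, we get $\Bl(x,y)=0$, a contradiction.

(2) Infection along curves of linking number zero does not change the Blanchfield pairing. Apply (1) with $\F=\Q$ to parallels of two axes of the outermost operator. One of them has level $j+1$, and it is the meridian of the next companion. Repeat this $n$ times.
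\end{proof}

Recall that $\rhot(\partial X,\phi)=\sign^{(2)}_\Gamma(X)-\sign(X)$ for $\phi\colon\pi_1(X)\to\Gamma$. If a homomorphism on $\pi_1(M(J))$ has image $\Z_p$, its $\rho$-invariant is $\rho(J,\Z_p)$ \cite[Lemma 8.7]{CO}.

\begin{lemma}\label{lem:negative}
Let $X$ be a $0$-negaton, and let $\phi$ be the projection onto $\Gamma=\Gamma_m$ or $\Gamma_{m,p}$. Suppose $X$ contains disjoint codimension zero submanifolds $V_a$ with $\sum b_2(V_a)=b_2(X)$, each of one of the following types:
\begin{enumerate}
\item $V_a$ is negative definite and $\phi$ is trivial on it;
\item $V_a$ is a $0$-negaton for a knot $J$ with $\rho(J,\Z_p)=0$, and $\phi(\pi_1(V_a))\cong\Z_p$.
\end{enumerate}
Then $X$ is negative over $\Gamma$, and $\rhot(\partial X,\phi)=0$.
\end{lemma}

\begin{proof}
In both cases $\sign^{(2)}_\Gamma(V_a)=-b_2(V_a)$. So the $L^2$-intersection form of $V_a$ has a negative definite part of dimension at least $b_2(V_a)$. These parts are mutually orthogonal in $X$, so the negative part for $X$ has dimension at least $b_2(X)$. By \eqref{eq:rank}, its dimension is exactly $b_2(X)$, and the positive part has dimension zero. This gives $\rhot=0$. A Hilbert $\Gamma$-module of dimension zero is zero, so $x\cdot x\le0$ for all $L^2$-classes, and in particular for finite cycles in the cover.
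\end{proof}

\subsection{A negaton from a linear relation}\label{sub:relation}

Fix a composition $P=P_a$ of $n$ doubling operators, and let $K_i=P(L_i)$. By \ref{N2}, $K_i$ lies in $\cT_{n+1}$ and is $m$-positive for all $m$. It is obtained from $P(R)$ by infection along a number of copies of $\alpha$ and $\beta$, all in the $(n+1)$st derived subgroup of the knot group.

By Cheeger and Gromov~\cite{CG}, the $\rho$-invariants of a fixed closed 3-manifold are bounded independently of the homomorphism. Choose $i_0\ge a$ such that
\begin{equation}\label{eq:CG}
|\rhot(M(P(R)),\psi)|\le i_0\quad\text{for all }\psi.
\end{equation}

Suppose that a nontrivial combination $K=\sum_{j\ge i_0}a_jK_j$ lies in $\cT_{n+2}$. Let $i$ be the least index with $a_i\ne0$. We may assume $a_i>0$. Put $p=p_i$. Then $K_i$ is concordant to a connected sum of $K$, some knots $-K_j$ with $j\ge i$, and some knots $K_j$ with $j>i$.

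For $K$ and for each $-K_j$ choose an $(n+2)$-negaton. For each $K_j$ take the $(n+1)$-negaton of \ref{N2}, built from the slice knot $P(R(U,D_{N_j}))$ and $0$-negatons for $J_j$. By \ref{N3} these combine to an $(n+1)$-negaton $X$ for $K_i$. Let
\[
\phi\colon\pi_1(X)\to\Gamma=\Gamma_{n+1,p}
\]
be the projection.

The homomorphism $\phi$ is trivial on neighborhoods of the surfaces in the $(n+2)$-negatons. The group of each $0$-negaton for $J_j$ is normally generated by a meridian and maps into the elementary abelian $p$-group $\phi(\pi_r^{(n+1)})$. So its image has order $1$ or $p$. By \eqref{eq:J} and Lemma~\ref{lem:negative},
\begin{equation}\label{eq:X}
X\text{ is negative over }\Gamma,\qquad\rhot(M(K_i),\phi)=0.
\end{equation}
For the same reason, the group of each copy of $E_{J_i}$ or $E_{D_{N_i}}$ in $M(K_i)$ has image of order $1$ or $p$, generated by the meridian.

By Lemma~\ref{lem:survive}(2), some copy of $E_{L_i}$ has meridian of level $n$. Apply Lemma~\ref{lem:survive}(1) to this copy, with $\F=\F_p$ and parallels of $\alpha,\beta$. We find that one of the following holds.

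\smallskip\noindent\textbf{Case 1.} $\phi(\alpha)\ne1$ for some copy of $\alpha$.

\smallskip\noindent\textbf{Case 2.} $\phi(\beta)\ne1$ for some copy of $\beta$.

\smallskip
To prove Theorem~\ref{thm:A} it remains to exclude both.

\section{Case 1: Signatures}\label{sec:case1}

Since $\phi$ is abelian on the companion exteriors, its restriction to $\pi_1(M(K_i))$ factors through a homomorphism $\psi$ on $\pi_1(M(P(R)))$. In this situation each infection adds to $\rhot$ the $\rho$-invariant of the zero surgery on its companion (\cite[Proposition 3.2]{COT04}; see \cite[Section 4]{Cha14} for groups with torsion). The signature function of $D_{N_i}$ vanishes. Hence
\[
\rhot(M(K_i),\phi)=\rhot(M(P(R)),\psi)+u\cdot\rho(J_i,\Z_p),
\]
where $u$ is the number of copies of $\alpha$ not killed by $\phi$. The left side is zero by \eqref{eq:X}. By \eqref{eq:J} and \eqref{eq:CG} we get $u=0$. This excludes Case~1.

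\section{Case 2: F{\o}lner domains in amenable covers}\label{sec:case2}

The manifold $M(K_i)$ is obtained from $M(P(R(J_i,U)))$ by infection with $D_{N_i}$ along the copies of $\beta$. By \eqref{eq:N} and \eqref{eq:X}, Theorem~\ref{thm:C} excludes Case~2. In this section we deduce Theorem~\ref{thm:C} from the following estimate.

Call a Riemannian metric \emph{tame} if its sectional curvatures lie in $[-1,1]$ and its injectivity radius is at least~$1$.

\begin{theorem}\label{thm:volume}
There is a universal constant $C_0$ with the following property. Let $X$ be a compact 4-manifold without closed components, whose intersection form is negative semidefinite and has $(-E_8)^{\oplus m}$ as an orthogonal summand. Then $m\le C_0\vol(\partial X)$ for every tame metric on $\partial X$.
\end{theorem}

\subsection{Lifts of the Whitehead curve}

By the symmetry of the Whitehead link, $E_D$ is obtained from a solid torus $\nu$ by infection with $T$ along a Whitehead curve $c$. In a connected cover of $\nu$ of degree $2\le\ell\le\infty$, the lifts of $c$ form a chain. Call two lifts \emph{adjacent} if they are consecutive in this chain.

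\begin{lemma}\label{lem:chain}
Each lift of $c$ lies in a ball, and these balls are disjoint for nonadjacent lifts. Infection with $T$ along one lift alone changes its ball by connected sum with $S^3_{1/2}(T)$.
\end{lemma}

\begin{proof}
In the universal cover $D^2\times\R$, the $j$th lift $c_j$ is an unknot in the ball $D^2\times[j-\frac14,j+\frac54]$. These balls embed in every cover of degree at least two and have the stated disjointness.

To find the lifted framing, regard $\nu$ as an unknot exterior and take the triple branched cover of $S^3$. There $\lk(c_0,c_1)=\lk(c_0,c_{-1})=\pm1$. If $c_0'$ is the lift of the zero pushoff $c'$, then $\sum_j\lk(c_0',c_j)=\lk(c',c)=0$. So $c_0$ has framing $\mp2$, and the summand is $S^3_{1/2}(T)$ or $S^3_{-1/2}(T)$. Changing the clasp changes the sign. It is the positive clasp that gives $+\frac12$; compare the description of the double branched cover of $D$ as $S^3_{1/2}(T\csum T)$ in~\cite{MO}. (One may instead take this as the definition of the clasp of $D$, since its sign is used nowhere else.)
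\end{proof}

We will remove copies of $E_T$ from the boundary of a 4-manifold in two ways. Each undoes one infection.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} Attach a $(-1)$-framed 2-handle along a null-homologous crossing circle in $E_T$. This changes a positive crossing and turns $E_T$ into a solid torus. It adds an orthogonal summand $\langle-1\rangle$ to the intersection form.
\item\label{R2} The manifold $S^3_{-1}(-T)$ bounds the $-E_8$ plumbing. One more $(-1)$-framed handle, along a parallel of $-T$, gives a filling of $S^3_{-1/2}(-T)=-S^3_{1/2}(T)$. If the boundary has a connected summand $S^3_{1/2}(T)$, glue this filling along the punctured summand. This removes the summand and adds $-E_8\oplus\langle-1\rangle$ orthogonally to the form.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:C}}

Fix a tame metric on $M$. Suppose that the meridian of some copy of $D_N$ survives in $\Gamma$. We will bound $N$ by a universal multiple of $\vol(M)$. We may assume that $\phi$ is onto. Let $\widetilde X$ be the $\Gamma$-cover.

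Infection with $D_N$ along a curve is infection with $D$ along $N$ parallel curves. Thus $\partial X$ is obtained from $M$ by infection with $T$ along Whitehead curves in disjoint solid tori, $N$ for each component of $\eta$. By the hypothesis on $\phi$, it is trivial on each $\pi_1(E_T)$ and descends to $\pi_1(M)$. So $\partial\widetilde X$ is obtained from a $\Gamma$-cover $\widetilde M$ by infection along all lifts of these curves. The group $\Gamma$ permutes the lifts of each curve freely. For at least $N$ of the solid tori the core is nontrivial in $\Gamma$, and Lemma~\ref{lem:chain} applies to their covers. Choose one lift of the Whitehead curve from each of $N$ such tori, and call these lifts $c^1,\dots,c^N$.

\subsubsection*{Step 1. The domain}
Choose a collar $\partial X\times[0,\frac12]$ and a smooth function $\chi\colon X\to[0,1]$ which equals the collar coordinate there and exceeds $\frac12$ elsewhere. We also write $\chi$ for its lift. Choose a compactly supported smooth $\psi\ge0$ on $\widetilde X$ with $\sum_{\gamma\in\Gamma}\psi\circ\gamma^{-1}=1$. For finite $F\subset\Gamma$ put
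\[
f_F=\chi\cdot\sum_{\gamma\in F}\psi\circ\gamma^{-1}.
\]

Choose a compact set $\Omega\subset\widetilde X$ such that the translates of its interior cover $\widetilde X$. Take it so large that its interior contains the collar over the following subsets of $\partial\widetilde X$:
\begin{itemize}
\item a fundamental domain which includes a whole lift of each $E_T$;
\item the regions corresponding to the balls of $c^1,\dots,c^N$ and to the lifts adjacent to these curves.
\end{itemize}
Let $A\subset\Gamma$ be a finite set containing $1$ and every $\gamma$ for which $\gamma\cdot\operatorname{supp}\psi$ meets $\Omega$. On $g\Omega$, the function $f_F$ is a translate of $f_{g^{-1}F\cap A}$. Since $A$ has finitely many subsets, Sard's theorem gives $\theta\in(0,\frac12)$ which is a regular value of $f_F$ for every $F$. Set
\[
X_F=\{f_F\ge\theta\},\qquad Y_F=\partial X_F=\{f_F=\theta\}.
\]
Then $X_F$ is a compact submanifold of the interior of $\widetilde X$, without closed components. Its intersection form is negative semidefinite.

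Call $g$ \emph{inner} if $gA\subset F$, \emph{outer} if $gA\cap F=\varnothing$, and \emph{frontier} otherwise. If $g$ is inner, then $Y_F$ coincides with $\partial\widetilde X\times\{\theta\}$ in $g\Omega$, with the same orientation. If $g$ is outer, then $Y_F$ misses $g\Omega$. Given $0<\epsilon<\frac12$, amenability provides a nonempty $F$ with at most $\epsilon|F|$ frontier elements. The number of inner elements is then between $|F|/2$ and~$|F|$.

\subsubsection*{Step 2. The intersection form}
Call a copy of $E_T\times\{\theta\}$ \emph{removable} if it lies in the interior of $g\Omega$ for some inner $g$. The curves $gc^j$, with $g$ inner and $1\le j\le N$, are distinct, and each is adjacent to at most two others. Select at least a third of them, pairwise nonadjacent.

Apply \ref{R1} to every removable copy that was not selected. This includes all the copies adjacent to selected ones. By Lemma~\ref{lem:chain}, the selected copies now form disjoint connected summands $S^3_{1/2}(T)$ of the boundary. Apply \ref{R2} to them. We obtain a negative semidefinite 4-manifold $X_F'$ whose form has a summand $(-E_8)^{\oplus m}$, where
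\begin{equation}\label{eq:m}
m\ge N|F|/6.
\end{equation}
Its boundary $Y_F'$ is $Y_F$ with every removable copy replaced by the original solid torus of~$\widetilde M$.

\subsubsection*{Step 3. The volume}
Give $\partial X$ a metric which agrees with that of $M$ on a neighborhood of the complement of the interiors of the copies of $E_T$. Extend it over $X$ as a product on the collar. Give $Y_F'$ the induced metric, using the metric of $M$ on the restored solid tori.

For each radius $r$, the part of $Y_F'$ within distance $r$ of $g\Omega$ depends only on the intersection of $g^{-1}F$ with a fixed finite set. So there are finitely many local models. Hence the curvature, its derivatives and the reciprocal of the injectivity radius of $Y_F'$ are bounded independently of $F$. These bounds may depend on $X$, $\phi$ and~$N$.

Let $Z\subset Y_F'$ be the part of $Y_F\cap Y_F'$ which lies in frontier translates of $\Omega$. It is covered by at most $C_1\epsilon|F|$ unit balls, with $C_1$ independent of $F$. The complement of $Z$ is isometric to an open subset of $\widetilde M$. This subset lies in the translates of a fundamental domain by the inner and frontier elements, so its volume is at most $2|F|\vol(M)$.

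We now enlarge the metric near $Z$ only. Choose $b\ge0$, independent of $F$, such that multiplying all lengths in $Y_F'$ by $e^b$ gives a tame metric. By bounded geometry, the distance from $Z$ is within bounded error of a smooth function whose gradient and Hessian are bounded independently of $F$. Compose this function with a slowly varying cutoff. We obtain $u\colon Y_F'\to[0,b]$ with $|\nabla u|,|\nabla^2u|\le1$, equal to $b$ on the $3$-neighborhood of $Z$ and zero outside its $r$-neighborhood, with $r$ independent of~$F$. (If $Z$ is empty, take $u=0$.)

Multiply lengths by $e^u$. On the $2$-neighborhood of $Z$ the new metric is tame. At any other point, the old unit ball is isometric to a ball in $\widetilde M$, and on it $u$ differs from a nonnegative constant by a function with universal $C^2$ bounds. So the curvature is universally bounded, and by \cite{CGT} the injectivity radius has a universal positive lower bound. Rescaling by a universal constant gives a tame metric on $Y_F'$ with
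\begin{equation}\label{eq:vol}
\vol(Y_F')\le C_2\big(2\vol(M)+C_3\epsilon\big)|F|.
\end{equation}
Here $C_2$ is universal, and $C_3$ is independent of $F$ and~$\epsilon$.

Apply Theorem~\ref{thm:volume} to $X_F'$. By \eqref{eq:m} and \eqref{eq:vol},
\[
N/6\le C_0C_2\big(2\vol(M)+C_3\epsilon\big).
\]
Letting $\epsilon\to0$ proves Theorem~\ref{thm:C} with $N(M)=12C_0C_2\vol(M)$. \qed

\section{The volume bound}\label{sec:volume}

In this section we prove Theorem~\ref{thm:volume}. This completes the proofs of Theorems \ref{thm:A} and~\ref{thm:C}. We use monopole Floer homology over $\F_2$, with the conventions of Kronheimer and Mrowka~\cite{KM}.

\subsection{Reductions and coefficients}

Let $Y=\partial X$. Write the quotient of $H_2(X)$ by the radical of the form as $\Lambda_0\oplus(-E_8)^{\oplus m}$. By Owens and Strle \cite[Theorem 1]{OS}, a definite integral lattice of rank $r$ has a characteristic covector $\xi$ with $|\xi^2|\le r$. Take such a covector on $\Lambda_0$, extend it by zero, and pull it back to $H_2(X)$. It is the evaluation of $c_1(\fs)$ for some spin$^c$ structure $\fs$. It vanishes on the image of $H_2(Y)$, so $\fs|_Y$ is torsion, and
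\[
\kappa:=\tfrac14\big(c_1(\fs)^2+b^-(X)\big)\ge2m.
\]
We will show that $\kappa$ is at most a universal multiple of $\vol(Y)$, for every $\fs$ which is torsion on~$Y$.

Both quantities are additive over components, so assume $X$ is connected. Drill out arcs to join the components of $Y$ in a chain. The connected sum has a tame metric whose volume is larger by at most a universal factor, because each component has volume bounded below. Next, surger loops of infinite order in $H_1(X)$ to arrange $b_1(X)=0$. Neither operation changes the form modulo its radical or the number $\kappa$. Finally, by smoothing the metric~\cite{BMR} and rescaling, we may assume universal bounds on all derivatives of the curvature of $Y$.

Put $v=\vol(Y)$. We write $O(v)$ for a quantity bounded in absolute value by a universal multiple of $v$. Universal constants are $O(v)$.

Let $W$ be $X$ minus a ball, regarded as a cobordism from $S^3$ to $Y$. Let $\fa_0$ be the lowest boundary-stable critical point for $S^3$, placed in degree zero. For a configuration $\fb$ on $Y$, let $\Lambda_\fb$ be the $\F_2$-vector space with basis the homotopy classes $z$ of configurations on $(W,\fs)$ from $\fa_0$ to $\fb$. Since $H^1(W)=0$, the group $H^1(Y)$ acts freely and transitively on this basis. Thus $\Lambda$ is the local system given by the regular representation of the fundamental group of the blown-up configuration space.

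Counting each solution on $(W,\fs)$ with its class $z$ gives a commutative diagram \cite[Sections 22.6, 23.3 and 25]{KM}
\begin{equation}\label{eq:square}
\begin{array}{ccc}
\HMbar_j(S^3)&\longrightarrow&\HMbar_{j+\kappa}(Y,\fs;\Lambda)\\[2pt]
{\scriptstyle i_*}\big\downarrow&&\big\downarrow{\scriptstyle i_*}\\[4pt]
\HMto_j(S^3)&\longrightarrow&\HMto_{j+\kappa}(Y,\fs;\Lambda).
\end{array}
\end{equation}
Here we grade critical points on $Y$ by
\[
\gr(\fb)=\kappa-\gr_z(\fa_0,W,\fb),
\]
where $\gr_z$ is the formal dimension of the moduli space. This does not depend on $z$, because $\fs|_Y$ is torsion.

\begin{lemma}\label{lem:high}
There is a universal $C$ such that the right vertical map in \eqref{eq:square} is injective in degrees greater than $Cv$.
\end{lemma}

\begin{lemma}\label{lem:bar}
The top map in \eqref{eq:square} is injective.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
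We have $\HMbar_{-2}(S^3)=\F_2$ and $\HMto_{-2}(S^3)=0$. By Lemma~\ref{lem:bar}, the right vertical map has a kernel in degree $\kappa-2$. By Lemma~\ref{lem:high}, $\kappa-2\le Cv$.
\end{proof}

\subsection{Grading and energy}

The Chern--Simons--Dirac functional, based at a connection $B_0$ with $B_0^t$ flat, is
\[
\cL(B,\Psi)=-\frac18\int_Y(B^t-B_0^t)\wedge F_{B^t}+\frac12\int_Y\langle D_B\Psi,\Psi\rangle.
\]
It is gauge invariant, and it vanishes at the reducible critical points. We do not bound its other critical values. We show instead that irreducible critical points of high degree have negative energy, so they cannot flow to a reducible.

\begin{lemma}\label{lem:grading}
There is a universal $C$ such that the following hold for every sufficiently small admissible perturbation.
\begin{enumerate}
\item Each irreducible critical point satisfies $|\gr(\fb)+\cL(\fb)/2\pi^2|\le Cv$.
\item Each boundary-unstable critical point satisfies $\gr(\fb)\le Cv$.
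\end{enumerate}
\end{lemma}

\begin{proof}
Let $(B,\Psi)$ be an unperturbed critical point. The Weitzenb\"ock formula and the maximum principle bound $|\Psi|$, and hence $|F_{B^t}|$, in terms of the scalar curvature. Elliptic regularity in Coulomb gauge on balls of a fixed radius then gives universal bounds on all covariant derivatives of $\Psi$ and $F_{B^t}$.

Let $H$ be either $D_B$ or the odd signature operator of $Y$. Then
\begin{equation}\label{eq:spectral}
\Tr e^{-H^2}=O(v),\qquad\eta(H)=O(v),
\end{equation}
where $\eta(H)$ is the eta invariant. These are the estimates of \cite{CG,Ra}, and we recall the reason. The first follows from the pointwise bound on the heat kernel in bounded geometry. For the second, write $\eta(H)=\pi^{-1/2}\int_0^\infty t^{-1/2}\Tr(He^{-tH^2})\,dt$. The part with $t\ge1$ is bounded in absolute value by $\Tr e^{-H^2}$. For $t\le1$ the pointwise trace is $O(t^{1/2})$ by \cite{BF}, with a constant controlled by the local geometry. By \eqref{eq:spectral}, $H$ has $O(v)$ eigenvalues in any fixed interval. In particular $b_1(Y)$ and $\dim\Ker D_B$ are $O(v)$.

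Extend $B$ to a spin$^c$ connection $A$ on $W$, of product form near the boundary and flat on $S^3$. Since $D_B\Psi=0$, Stokes' theorem gives
\[
\int_Wc_1(A^t)^2=c_1(\fs)^2+\frac2{\pi^2}\cL(B,\Psi).
\]
Apply the Atiyah--Patodi--Singer theorem~\cite{APS} to the Dirac and signature operators, and eliminate the Pontryagin integral. By \eqref{eq:spectral},
\begin{equation}\label{eq:index}
\ind_\R D_A^+=\frac14\Big(\int_Wc_1(A^t)^2-\sign(W)\Big)+O(v)=\kappa+\frac{\cL(B,\Psi)}{2\pi^2}+O(v).
\end{equation}
Since $b_1(W)=b^+(W)=0$, the index of $d^*\oplus d^+$ is bounded by a universal multiple of $1+b_1(Y)$, so it is $O(v)$.

By compactness, each critical point $\fb$ of a small perturbation is close, after blowing down and modulo gauge, to some unperturbed critical point $(B,\Psi)$. Suppose $\fb$ is irreducible. Its extended Hessian differs from the direct sum of the two operators $H$ by a bundle endomorphism of universally bounded norm and an arbitrarily small relatively bounded operator. The spectral flow between them is at most the number of eigenvalues of the direct sum in a fixed interval, so it is $O(v)$. Thus $\gr_z(\fa_0,W,\fb)$ equals the right side of \eqref{eq:index} up to $O(v)$. This proves~(1).

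Over a reducible, the highest boundary-unstable critical point corresponds to the negative Dirac eigenvalue nearest zero. Its formal dimension differs by a bounded amount from the index before blowing up. The same estimate, now with $\cL(B,\Psi)=0$, shows that its degree is $O(v)$. This proves~(2).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:high}]
Take the perturbation so small that Lemma~\ref{lem:grading} holds, the perturbed functional differs from $\cL$ by less than $1$ at all critical points, and its values at reducible critical points lie in $(-1,1)$.

Recall that $\check C=C^o\oplus C^s$ and $\bar C_j=C^s_j\oplus C^u_{j+1}$, where $o,s,u$ denote the irreducible, boundary-stable and boundary-unstable generators. Let $j>Cv$. There are no boundary-unstable generators of degree $j$ or more. So, by \cite[Section 22]{KM}, the map $i$ in degree $j$ is the inclusion of $\bar C_j=C^s_j$, and in degree $j+1$ we have
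\[
\check\partial(y_o,y_s)=(\partial^o_oy_o,\ \partial^o_sy_o+\bar\partial y_s).
\]
An irreducible generator of degree $j+1$ has $\cL<-2\pi^2$ by Lemma~\ref{lem:grading}(1). The perturbed functional decreases along trajectories, so $\partial^o_sy_o=0$. Therefore a cycle of $\bar C_j$ which bounds in $\check C$ already bounds in~$\bar C$.
\end{proof}

\subsection{The reducible solutions}

\begin{proof}[Proof of Lemma~\ref{lem:bar}]
The map does not depend on the perturbation, so we may use one as in \cite[Section 35.1]{KM}. Attach cylindrical ends to $W$. Since $b_1(W)=b^+(W)=0$ and $\fs$ is torsion on the ends, there is a spin$^c$ connection $A_0$, unique up to gauge, such that $F_{A_0^t}$ is anti-self-dual and square integrable~\cite{APS}.

Let $\mathbb T$ be the torus of flat connections on $Y$, and let $\pr$ be the harmonic projection from connections on $Y$ to $\mathbb T$. Along the cylinder over $Y$, the point $x_0=\pr(A_0(t))$ is constant. Choose a Morse--Smale function $f$ on $\mathbb T$ whose only local minimum is $x_0$. Perturb $\cL$ by $f\circ\pr$, and cut off this perturbation in a collar of $Y$ in~$W$.

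First consider the reducible solutions before blowing up. On a cylinder the equations decouple. The harmonic part $h(t)$ follows the downward gradient flow of $f$, multiplied by the cutoff, and the coexact part satisfies the unperturbed linear equation. So the critical points and trajectories on $Y$ are those of $f$, and they are regular.

Let $A$ be a solution on $W$, and let $t_0$ be the inner end of the collar. Subtracting $h(t)-h(t_0)$ for $t\ge t_0$ gives an unperturbed solution, which must be $A_0$. Hence $h(t_0)=x_0$, so $h$ is constant and $A=A_0$. The same subtraction identifies the linearized problem at $A_0$ with the unperturbed one for 1-forms having harmonic limits. Its kernel modulo gauge and its cokernel vanish, because $b_1(W)=b^+(W)=0$. Thus $A_0$ is the only reducible solution on $W$, and it is regular. The space of reducible solutions with limit $x$ has formal dimension $-\ind(x)$.

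Now make a small further perturbation so that the blown-up moduli spaces are regular. This does not change the finite regular counts above. Regularity of a blown-up reducible solution implies regularity of the solution below it. Over each critical point $x$ of $f$, the complex $\bar C$ has one generator in each degree of a coset of $2\Z$, with parity determined by $\ind(x)$.

Consider an isolated reducible trajectory, or the reducible solution on $W$, and choose generators at its ends for which the blown-up count is zero-dimensional. The corresponding weighted Dirac operator has complex index one. By regularity its kernel is a line with the prescribed asymptotics. So the solution has exactly one lift to the blow-up.

Filter $\bar C$ by $\ind(x)$. The differential lowers this filtration. By the previous paragraph, the part which lowers it by one is the Morse differential of $f$ with coefficients in $\Lambda$. Since $H_*(\mathbb T;\Lambda)$ is the homology of the universal cover of $\mathbb T$, it is $\F_2$ in degree zero and vanishes otherwise. So the spectral sequence of this finite filtration collapses at $E^2$. Every generator over $x_0$, multiplied by a basis element of $\Lambda$, represents a nonzero class. The cobordism map takes each generator for $S^3$ to such an element.
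\end{proof}

\section{General satellite operators}\label{sec:general}

We use rational solvability as in \cite[Section 4]{COT03}, formulated with the rational derived series as in~\cite{CHL09}. A knot $K$ is \emph{rationally $n$-solvable} if $M(K)$ bounds a 4-manifold $X$, with fundamental group $\pi$, such that:
\begin{enumerate}
\item $H_1(M(K);\Q)\to H_1(X;\Q)$ is an isomorphism;
\item there are classes $\ell_a,d_a\in H_2(X;\Q[\pi/\pi_r^{(n)}])$ which project to a basis of $H_2(X;\Q)$ and have equivariant intersections $\lambda(\ell_a,\ell_b)=0$, $\lambda(\ell_a,d_b)=\delta_{ab}$.
\end{enumerate}

Let $P$, $J$ and $n$ be as in Theorem~\ref{thm:B}, and put $Q(L)=P(L)\csum-P(U)$. This is a satellite operator with $Q(U)$ slice. It preserves topological sliceness, and by \ref{N2} it preserves $m$-positivity and $m$-negativity.

\begin{lemma}\label{lem:essential}
For any knot $L$ and any $n$-negaton $X$ for $Q(L)$, the meridian of some copy of $L$ has level less than~$n$.
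\end{lemma}

\begin{proof}
Suppose all these meridians lie in $\pi_1(X)_r^{(n)}$. Choose a sequence of crossing changes from $L$ to $J$. Realize it in each copy of $E_L$ by successively attaching $(\pm1)$-framed 2-handles along null-homologous crossing circles. We obtain $X'$ with $\partial X'=M(Q(J))$ and the same first homology.

Each handle core, capped off by a surface in the knot exterior at its own stage, gives a surface of square $\pm1$. These surfaces are disjoint from each other and from the surfaces of $X$. Their fundamental groups lie in the normal closure of the meridians, hence in $\pi_1(X')_r^{(n)}$. Add copies of $\pm\mathbb{CP}^2$ so that the basis surfaces come in pairs $\Sigma_a^+,\Sigma_a^-$ of squares $+1$ and $-1$. Their lifts give classes $\ell_a=\Sigma_a^++\Sigma_a^-$ and $d_a=\Sigma_a^+$. Thus $Q(J)$ is rationally $n$-solvable, contrary to the hypothesis.
\end{proof}

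\begin{proof}[Proof of Theorem~\ref{thm:B}]
For each $k\ge0$ choose $N>N\big(M(Q(S^k(U)))\big)$, and let $A_k=Q(S^k(D_N))$. This knot is topologically slice and $m$-positive for all $m$. Since $S(D_N)$ is $0$-negative, $A_k\in\cT_{k-1}$ for $k\ge1$.

Suppose $A_k$ has an $(n+k)$-negaton $X$. By Lemmas \ref{lem:essential} and~\ref{lem:survive}(2), some copy of $D_N$ has meridian of level less than $n+k$. Let $j$ be the least level of such a meridian, and let $\Gamma=\Gamma_{j+1}$. Every copy of $\pi_1(E_{D_N})$ has abelian image in $\Gamma$, and one of the meridians survives. Since $j+1\le n+k$, Lemma~\ref{lem:negative}, applied to neighborhoods of the basis surfaces, shows that $X$ is negative over $\Gamma$. This contradicts Theorem~\ref{thm:C}.

So $A_k$ is not $(n+k)$-negative. No positive multiple $aA_k$ is $(n+k)$-negative either, because $A_k=aA_k+(a-1)(-A_k)$ and $-A_k$ is $(n+k)$-negative. Hence, for $k\ge1$, the knot $A_k$ has infinite order in $\cT_{k-1}/\cT_{n+k}$.

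Now take $k=1+s(n+1)$ for $s=0,1,2,\ldots$. In a nontrivial linear combination of these knots, let $A_k$ be the first with a nonzero coefficient. All the later ones lie in $\cT_{n+k}$, so the combination is nonzero modulo $\cT_{n+k}$. The knots are therefore independent modulo $\bigcap_m\cT_m$.
\end{proof}

\begin{remark}
The case $k=0$ shows that $P(D_N)\csum-P(U)$ has infinite order for all large $N$. So $P$ is already nonconstant on knots with Alexander polynomial one. If $P$ is a composition of $n$ doubling operators, the same argument applies directly to $P(D_N)$, using Lemma~\ref{lem:survive}(2) alone. It shows that $P(D_N)$ has infinite order in $\cT/\cT_{n+1}$ for all large $N$. This includes the iterated $9_{46}$ doubles of~\cite{CHL09}, with $D_N$ in place of the innermost knot of large signature.
\end{remark}

\end{document}
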